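\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Der}{Der}
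\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}

\title{\textbf{Totally Invariant Divisors over Log Terminal Singularities\\ with an Endomorphism}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an isolated log terminal singularity, of any dimension, which admits a non-invertible finite endomorphism is weighted homogeneous. Unless it is a quotient singularity, an iterate of the endomorphism has a totally invariant divisor over the singular point and is, up to terms of higher order, the cone over a polarized endomorphism of a projective variety. As an application, the threefold node is the only isolated complete intersection singularity of dimension at least three with a non-invertible finite endomorphism.
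\end{abstract}

\section{Introduction}

A non-invertible endomorphism puts strong constraints on a complex variety and on its totally invariant subvarieties. In $\p^n$ these subvarieties were conjectured to be linear. After work of Beauville \cite{Bea} and H\"oring \cite{Hor}, Mabed \cite{Mab} treated divisors with isolated singularities and Broustet--H\"oring \cite{BH26} treated normal divisors. Proofs of the whole conjecture were recently given by Luo--Meng \cite{LM} and Matsuzawa--Yoshikawa \cite{MY}. Behind it lies a more basic problem: which varieties, and which singularities, carry such an endomorphism at all? We study the local form of this problem.

Let $(X,x)$ be a normal isolated singularity of dimension $n\geq2$ and let $f:(X,x)\to(X,x)$ be a finite endomorphism of degree $d\geq2$. Two families of examples are classical: quotient singularities, and vertices of cones over projective varieties with a polarized endomorphism. In the second family, the divisor obtained by blowing up the vertex is totally invariant in the following sense. A prime divisor $E$ over $x$ is \emph{totally invariant} if every valuation $v$ with $v\circ f^*=\ord_E$ is a multiple of $\ord_E$.

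\begin{question}\label{q}
Does every isolated klt singularity with a non-invertible finite endomorphism belong to one of these two families?
\end{question}

Surface singularities with an endomorphism were classified by Wahl \cite{Wah} and Favre \cite{Fav}, and their valuative dynamics is described in \cite{GR}. In higher dimension, Boucksom, de Fernex and Favre \cite[Thm B]{BdFF} proved that a $\Q$-Gorenstein $X$ is log canonical, and that it is klt as soon as $f$ ramifies in codimension one. This was extended in \cite{BH14,Zha,Yos}, and a higher Du Bois property is obtained in \cite{DB} for contracting $f$. None of these results describes the structure of $X$ in the klt case. Weighted homogeneity is known when $X$ has a contracting \emph{automorphism} (Favre--Ruggiero \cite{FR}, Morvan \cite{Mor}); there the grading comes from the differential of the map, which in our situation is typically nilpotent. We answer Question \ref{q} by two theorems.

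\begin{thm}\label{thmA}
Let $(X,x)$ be an isolated klt singularity of dimension $n$ which is not a quotient singularity, and let $f$ be a finite endomorphism of $(X,x)$ of degree $d\geq2$. Then $f^n$ has a totally invariant divisor over $x$.
\end{thm}

The statement fails on a smooth germ, as the map $(z_1^2,z_2^3)$ shows. Thus it is the singularity that forces the divisor to exist. We detect it on the affine closure of the cotangent bundle of $X\setminus\{x\}$, and we single it out by minimizing a volume.

\begin{thm}\label{thmB}
Let $(X,x)$ be an isolated klt singularity of dimension $n$, possibly smooth, and let $f$ be a finite endomorphism of degree $d\geq2$. Assume that $X$ is not a quotient singularity, or that $f$ has a totally invariant divisor over $x$. Then there are a finitely generated graded algebra $S=\bigoplus_{j\geq0}S_j$ with $S_0=\C$, a finite endomorphism $\varphi$ of $S$ with $\varphi(S_j)\subset S_{dj}$, and an isomorphism $\widehat\cO_{X,x}\simeq\prod_jS_j$ such that
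\[
(f^n)^*h-\varphi(h)\in\prod_{i>dj}S_i\qquad\text{for all }h\in S_j.
\]
\end{thm}

So $X$ is a cone over $\Proj S$, and the leading part of $f^n$ is the cone over a polarized endomorphism of $\Proj S$. The local classification problem therefore becomes a projective one.

\begin{cor}\label{cormain}
An isolated klt singularity has a non-invertible finite endomorphism if and only if it is the vertex of a weighted homogeneous variety with a non-invertible homogeneous finite endomorphism. In particular, a $\Q$-Gorenstein isolated singularity with a finite endomorphism that ramifies in codimension one is weighted homogeneous.
\end{cor}

The klt hypothesis cannot be dropped: cusp singularities have endomorphisms \cite{Fav} and are not weighted homogeneous. Further corollaries are gathered in the conclusion. We do not solve the remaining projective problem, for which one expects finite quotients of toric varieties (see \cite{MYY}), and we do not treat non-isolated singularities.

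\section{Valuations and finite maps}

By Artin's theorem \cite{Art} we may assume that $X$ is a normal affine variety and that $X^\circ=X\setminus\{x\}$ is smooth. Let $(R,\m)$ be the completed local ring at $x$ and let $K$ be its fraction field. We only use the finite homomorphism $f^*:R\to R$. Differential forms on $R$ are the continuous ones.

The local fundamental group $G$ of a klt singularity is finite \cite{Bra}. The map $f$ lifts to the universal cover, with the same degree, and two lifts differ by an element of $G$. We work on this cover and come back to $X$ at the end of Section \ref{seccone}. Until then we assume:
\begin{equation}\label{star}
\text{$\Spec R\setminus\{\m\}$ is simply connected, a finite group $G$ acts on $R$, and $f\circ G\subset G\circ f$.}
\end{equation}
In particular $K_X$ is Cartier. After shrinking $X$ we fix a generator $\omega$ of the canonical sheaf.

Let $\Val$ be the set of quasi-monomial valuations centred at $x$, and let $A$ be the log discrepancy. The Izumi inequality \cite{Li} gives a constant $C_0$ such that
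\begin{equation}\label{izumi}
v(\m)\cdot\ord_\m\ \leq\ v\ \leq\ C_0\,A(v)\cdot\ord_\m\qquad(v\in\Val).
\end{equation}
So $v$ extends to $K$ by continuity, with the same associated graded ring. We write $\bar h$ for the initial form of $h$. Conversely, a real valuation of $K$ centred at $\m$ lies in $\Val$ if there are $y_1,\dots,y_n\in K$ with algebraically independent initial forms \cite[Prop.~2.8]{ELS}. We call such a family a \emph{logarithmic basis}. We put $\dlog y=\bigwedge\dlog y_j$ and denote by $D_1,\dots,D_n$ the derivations dual to the $\dlog y_j$.

\begin{lm}\label{lmlog}
Let $y$ be a logarithmic basis of $v\in\Val$. Then $v(D_jh)\geq v(h)$ for all $h\in K$, and the $D_j$ induce on $\gr_vK$ the derivations dual to the $\dlog\bar y_j$. Moreover $v(\omega/\dlog y)=A(v)$, and $v(\omega/\dlog z)\leq A(v)$ for every family $z$ with $\dlog z\neq0$.
\end{lm}

\begin{proof}
Choose a smooth model on which $v$ is monomial at the generic point of a stratum. Let $y$ consist of the equations of the stratum and of units lifting a transcendence basis of its function field. For this $y$ the assertions on $D_j$ and the equality are clear on $\C(X)$, and they pass to $K$ by continuity. For any $z$, the entries of the matrix $(D_jz_i/z_i)$ have non-negative value, and they reduce to the logarithmic Jacobian matrix of the $\bar z_i$. The latter is invertible exactly when $z$ is a logarithmic basis. This proves the rest.
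\end{proof}

We put $\fa_t(v)=\{h\in R\mid v(h)\geq t\}$. The limit $\vol(v)=\lim n!\,t^{-n}\dim R/\fa_t(v)$ exists and equals $\lim t^{-n}e(\fa_t(v))$, where $e$ is the multiplicity \cite{Cut}. The first formula also defines the volume of a multiplicative filtration by $\m$-primary ideals.

Let $F$ be a finite endomorphism of degree $\delta$, and write $F^*\omega=J_F\,\omega$ with $J_F\in R$. An \emph{$F$-preimage} of $v\in\Val$ is a valuation $v'$ of $K$ with $v'\circ F^*=v$. If $y$ is a logarithmic basis of $v$, then $F^*y$ is one of $v'$. Hence $v'\in\Val$ and
\begin{equation}\label{ram}
A(v)=A(v')+v'(J_F).
\end{equation}
Since $F^*\fa_t(v)\subset\fa_t(v')$, we also have
\begin{equation}\label{volineq}
\vol(v')\leq\delta\vol(v).
\end{equation}
If $T^\delta+\sum_iF^*(h_i)T^{\delta-i}$ is the characteristic polynomial of $h\in R$ over $F^*K$, then the $h_i$ lie in $R$, and the Newton polygon gives
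\begin{equation}\label{newton}
\min_{v'}v'(h)=\min_i v(h_i)/i.
\end{equation}
Finally there is no defect in residue characteristic zero. So $\delta$ is the sum, over the preimages $v'$, of the degrees of the extensions $\gr_vK\to\gr_{v'}K$.

\section{Bound of the log discrepancy}

On a smooth germ, the preimages of a valuation can have arbitrarily large log discrepancy compared with their value on $\m$. This section shows that a singular germ always has valuations for which this does not happen.

\begin{prop}\label{propbound}
Assume \eqref{star} and that $X$ is singular. There is a constant $C$ with the following property. For every $l\geq1$ there is a divisorial $v\in\Val$ such that
\[
A(v')\leq C\,v'(\m)
\]
for every finite endomorphism $F$ of degree at most $l$ and every $F$-preimage $v'$ of $v$.
\end{prop}

We use the algebra of functions on the cotangent bundle $T^*X^\circ$,
\[
\cA=\bigoplus_{m\geq0}\cA_m,\qquad\cA_m=H^0(X^\circ,\Sym^mT_X).
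\]
Its finite generation, and the symplectic singularities of its spectrum, have been studied for varieties with large group actions by Fu and Liu \cite{FL} and, through a relative log canonical model as below, by Kononenko \cite{Kon}.

Vector fields are viewed as fibrewise linear functions on $T^*X^\circ$. Let $\lambda$ be the Liouville form and $\Omega=(d\lambda)^n/n!$. If $\theta_1,\dots,\theta_n$ are generically independent vector fields, then
\begin{equation}\label{liouville}
\Omega=\pm\,\omega\wedge d\theta_1\wedge\dots\wedge d\theta_n\,/\,\omega(\theta_1,\dots,\theta_n).
\end{equation}
The functions $\omega(\theta_1,\dots,\theta_n)$ with $\theta_i\in\cA_1$ have no common zero on $X^\circ$. So they generate an ideal containing $\m^{C_1}$ for some $C_1$.

Let $L$ be the fraction field of $\cA\otimes R$. A divisor over $T^*X^\circ$ whose centre on $X$ is $x$ defines a valuation $w$ of $L$, for which $\C(T^*X^\circ)$ is dense in $L$. We call the multiples of such $w$ divisorial. Lemma \ref{lmlog} holds for them with the same proof, with $\Omega$ in place of $\omega$ and $A_\Omega(\ord_D)=1+\ord_D\Omega$ in place of $A$. Residue fields are denoted by $\kappa$.

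A finite endomorphism $F$ has a cotangent lift $\Phi^*:L\to L$. It extends $F^*$, it preserves $\lambda$ and $\Omega$, and $L=K\otimes_{F^*K}\Phi^*L$.

\begin{lm}\label{lmlift}
Let $F$ have degree $\delta$. Let $w$ be a divisorial valuation of $L$ which is non-negative on $\cA_1,\dots,\cA_\delta$, and let $v'$ be an $F$-preimage of $v=w|_K$.
\begin{description}
\item[(i)] For every prime ideal $\fp$ of $\kappa(v')\otimes_{\kappa(v)}\kappa(w)$ there is a divisorial $w'$ with $w'|_K=v'$ and $w'\circ\Phi^*=w$, such that $\fp$ is the kernel of the map to $\kappa(w')$.
\item[(ii)] Every such $w'$ is non-negative on $\Der R$.
\end{description}
\end{lm}

\begin{proof}
By flatness $\cO_{v'}\otimes_{\cO_v}\cO_w$ is a subring of $L$. A valuation ring dominating its localization at $\fp$ gives (i).

Let $\theta\in\Der R$. At a prime of height one of $R$, choose local coordinates $x_j$ with dual derivations $\partial_j$. Then $\theta=\sum\theta(F^*x_j)\,\Phi^*\partial_j$ is integral over the image under $\Phi^*$ of the local symmetric algebra. This holds at every prime of height one. Hence the $i$-th coefficient of the characteristic polynomial of $\theta$ over $\Phi^*L$ lies in $\Phi^*(\cA_i\otimes R)$, and (ii) follows.
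\end{proof}

Let $M_l$ be the normalization of the spectrum of the $\cO(X)$-algebra generated by $\cA_1,\dots,\cA_l$. Over $X^\circ$ it equals $T^*X^\circ$. We fix a log resolution $\widetilde M_l\to M_l$ which is an isomorphism over $T^*X^\circ$ and for which the fibre over $x$ is supported on a simple normal crossing divisor $B$. The divisor of $\Omega$ is supported on $B$.

\begin{lm}\label{lmpole}
If $\Omega$ has a pole on $\widetilde M_l$, then the conclusion of Proposition \ref{propbound} holds for this $l$, with $C=C_1$.
\end{lm}

\begin{proof}
Let $w$ be the order of vanishing along a polar divisor, so that $A_\Omega(w)\leq0$. Its restriction $v$ to $K$ is divisorial. Given $F$ and $v'$, choose $w'$ as in Lemma \ref{lmlift}. Since $\Phi^*$ preserves $\Omega$ and logarithmic bases, $A_\Omega(w')\leq0$. Let $y$ be a logarithmic basis of $v'$, and choose $\theta_i\in\cA_1$ with $v'(\omega(\theta_1,\dots,\theta_n))\leq C_1v'(\m)$. By Lemma \ref{lmlog} and \eqref{liouville},
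\[
0\geq w'\big(\Omega/(\dlog y\wedge\dlog\theta)\big)=A(v')+\sum_iw'(\theta_i)-v'(\omega(\theta_1,\dots,\theta_n))\geq A(v')-C_1v'(\m).\qedhere
\]
\end{proof}

For the rest of the section we may thus assume that $\Omega$ is regular on $\widetilde M_l$ for some $l$.

\begin{lm}\label{lmfg}
The algebra $\cA$ is finitely generated, and $M=\Spec\cA$ has symplectic singularities for the form $d\lambda$.
\end{lm}

\begin{proof}
The pair $(\widetilde M_l,\frac12B)$ is klt. Its log canonical divisor is $\operatorname{div}\Omega+\frac12B$, which is effective with support exactly $B$. By \cite[Thm 1.2]{BCHM} the pair has a log canonical model $M'\to M_l$, and this is an isomorphism over $T^*X^\circ$. The image of $\operatorname{div}\Omega+\frac12B$ is an ample effective divisor on $M'$, and its support contains every prime divisor lying over $x$. The complement $M$ of this support is affine and klt, and $M\setminus T^*X^\circ$ has codimension at least two. Hence $\cO(M)=\cA$. The form $d\lambda$ is non-degenerate on $M_{\rm reg}$, and it extends to any resolution by \cite[Thm 1.4]{GKKP}.
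\end{proof}

We now follow the fibres of $M\to X$ as they approach $x$. Choose $m$ such that $\bigoplus_j\cA_{mj}$ is generated by $\cA_m$, and generators $s_0,\dots,s_p$ of $\cA_m$. They embed $\Proj\cA$ in $X\times\p^p$. The fibre over a point of $X^\circ$ is a copy of $\p^{n-1}$, whose Chow form is the resultant
\[
\operatorname{Res}\Big(\sum_ia_{1i}s_i,\dots,\sum_ia_{ni}s_i\Big),
\]
computed in any basis of the tangent space on which $\omega$ takes the value $1$. The coefficients of this polynomial in the $a_{ji}$ are regular on $X^\circ$, hence on $X$. They generate an ideal $\fr$ with no zero on $X^\circ$.

Let $X'\to X$ be the normalized blow-up of $\fr$ if $\fr\neq\cO_X$, and of $\m$ if $\fr=\cO_X$. We obtain a morphism $\gamma$ from $X'$ to the Chow variety of $\p^p$. For $z\in X'$, let $\Lambda_z\subset M$ be the cone over the support of $\gamma(z)$; it has pure dimension $n$. Let $\cL$ be the normalization of the closure of $T^*X^\circ$ in $X'\times_XM$. Its fibre over $z$ maps finitely onto $\Lambda_z$.

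Fix a prime divisor $E\subset X'$ over $x$, and let $\cL_1,\dots,\cL_k$ be the prime divisors of $\cL$ which dominate $E$. Take a logarithmic basis of $\ord_E$ in which $y_1$ is a local equation of $E$ and $y_2,\dots,y_n$ are units. Then $\lambda=\sum D_j\dlog y_j$. By \cite{GKKP} this form is regular at the generic point of each $\cL_i$. Therefore the functions $D_j$ are regular there, $D_1$ vanishes on $\cL_i$, and
\begin{equation}\label{lambda}
\lambda|_{\cL_i}=\sum_{j\geq2}D_j|_{\cL_i}\cdot\dlog\bar y_j.
\end{equation}

\begin{lm}\label{lmlag}
For general $z\in E$, every component of $\Lambda_z$ meets $M_{\rm reg}$ and is Lagrangian.
\end{lm}

\begin{proof}
By Kaledin \cite[Thm 2.3 and Lemma 2.9]{Kal}, $M$ is a finite union of smooth locally closed strata, the open one being $M_{\rm reg}$, and $d\lambda$ induces a symplectic form on each of them. Here the induced form is the pull-back of a reflexive form, and this pull-back is functorial \cite{Keb}. By \eqref{lambda}, the form $\lambda$ vanishes on the general fibre of $\cL_i\to E$. So each component of $\Lambda_z$ is isotropic in the stratum containing its generic point. As it has dimension $n$, this stratum has dimension $2n$.
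\end{proof}

\begin{lm}\label{lmsmooth}
If $\fr=\cO_X$, then $X$ is smooth.
\end{lm}

\begin{proof}
In this case $\Lambda_z$ is the whole fibre $M_x$. After shrinking $X$, there are $\sigma_1,\dots,\sigma_n\in\cA_m$ with invertible resultant. They define a finite morphism $M\to X\times\C^n$. Define $\cJ\in\cA$ by $\omega\wedge d\sigma_1\wedge\dots\wedge d\sigma_n=\cJ\,\Omega$.

We claim that $\cJ$ does not vanish identically on $M_x$. Put $v=\ord_E$, and let $w$ be an extension to $\C(M)$ of the Gauss valuation of $\C(X)(\sigma)$ over $v$. Its centre is the generic point of a component $Z$ of $M_x$, so it suffices to prove $w(\cJ)=0$. Choose a basis $\theta$ of the rational vector fields with $\omega(\theta_1,\dots,\theta_n)=1$. Then $\cJ=\pm\det(\partial\sigma_i/\partial\theta_j)$.

Choose homogeneous $b_i\in\cA$ which form a basis of $\C(X)[\theta]$ over $\C(X)[\sigma]$, and $0\neq c\in\cO(X)$ with $c\cA\subset\bigoplus\cO(X)[\sigma]b_i$. The products $\sigma^\beta b_i$ of degree at most $r$ form a basis $(h_a)$ of the polynomials of degree at most $r$. There are $N=\binom{n+r}n$ of them. Let $\Delta\in\C(X)$ be their determinant in the basis of monomials in $\theta$. The function $\Delta$ divides $c^N$ on $X^\circ$, hence on $X$, so $v(\Delta)\leq Nv(c)$.

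Up to a non-zero constant, $\Delta$ is the Wronskian $\det(\partial_\theta^\alpha h_a)_{|\alpha|\leq r}$. By the chain rule this Wronskian equals
\[
\pm\,\cJ^{\,rN/(n+1)}\det(\partial_\sigma^\alpha h_a)_{|\alpha|\leq r}.
\]
Since $(y,\sigma)$ is a logarithmic basis of $w$ and $w(\sigma_i)=0$, the derivations $\partial/\partial\sigma_i$ preserve the valuation ring of $w$. So the last determinant has non-negative value. We get $0\leq w(\cJ)\leq(n+1)v(c)/r$ for all $r$, which proves the claim.

Let $a$ be a general point of $Z$. Then $\cJ(a)\neq0$, the map $\sigma|_Z$ is \'etale at $a$, and $M$ is smooth at $a$ by Lemma \ref{lmlag}. So the germ of $\{\sigma=\sigma(a)\}$ at $a$ is smooth, finite over $(X,x)$, and \'etale over $X^\circ$. By \eqref{star} it is isomorphic to $(X,x)$.
\end{proof}

\begin{lm}\label{lmindep}
If $\fr\neq\cO_X$, then the images of $D_2,\dots,D_n$ in $\prod_i\C(\cL_i)$ are linearly independent over $\C(E)$.
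\end{lm}

\begin{proof}
By \eqref{lambda}, a linear relation gives a rational vector field $\partial\neq0$ on $E$ such that $\lambda(\tilde\partial)=0$ for every local lift $\tilde\partial$ of $\partial$ to any $\cL_i$. If $V$ is tangent to the fibres of $\cL_i\to E$, then so is $[V,\tilde\partial]$. Hence $d\lambda(V,\tilde\partial)=0$. By Lemma \ref{lmlag}, the image of $\tilde\partial$ in $M$ is therefore tangent to $\Lambda_z$. So $\Lambda_z$, and with it $\gamma(z)$, is constant along a general integral curve of $\partial$. But $X'$ is the normalized graph of the Chow map, so $\gamma|_E$ is finite. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propbound}]
By Lemmas \ref{lmpole} and \ref{lmsmooth} we may assume that we are in the situation of Lemma \ref{lmindep}. We show that $v=\ord_E$ works for all $l$, with $C=C_1+1$. Let $w_i$ be the multiple of $\ord_{\cL_i}$ which extends $v$; it is non-negative on $\cA$. Let $v'$ be an $F$-preimage of $v$. The derivations $D'_j=\Phi^*D_j$ are dual to the logarithmic basis $F^*y$ of $v'$.

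Let $N$ be the free $\cO_{v'}$-module generated by $\Der R$. Choose $g\in\m$ with $v'(g)=v'(\m)$, and let $H$ be the hyperplane of derivations of $K$ which kill $g$. We claim that
\begin{equation}\label{claim}
N\cap H\subset\bigoplus_j\cO_{v'}D'_j.
\end{equation}
Let $0\neq\theta=\sum a_jD'_j\in N\cap H$ and put $\mu=\min_{j\geq2}v'(a_j)$. By Lemma \ref{lmlog}, the $D'_jg/g$ lie in $\cO_{v'}$, and $D'_1g/g$ is a unit with residue $v'(g)/v'(F^*y_1)$. So $\theta(g)=0$ gives $v'(a_1)\geq\mu$. Choose $a\in K$ with $v'(a)=\mu$. By Lemma \ref{lmindep}, for some $i$ the element $\sum_{j\geq2}\overline{a_j/a}\otimes\bar D_j$ of the reduced ring $\kappa(v')\otimes_{\kappa(v)}\kappa(w_i)$ is non-zero. Since $w_i(D_1)>0$, Lemma \ref{lmlift}(i) gives a valuation $w'$ with $w'(\theta)=\mu$. By Lemma \ref{lmlift}(ii) we have $\mu\geq0$, which proves \eqref{claim}.

Take a basis $\theta_1,\dots,\theta_n$ of $N$ whose first $n-1$ elements lie in $H$. Modulo $H$ we have $\theta_n=bD'_1$, where $b=\theta_n(g)/D'_1(g)$ satisfies $v'(b)\geq-v'(\m)$. Using \eqref{claim} and Lemma \ref{lmlog}, we obtain
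\[
C_1v'(\m)\geq v'(\omega(\theta_1,\dots,\theta_n))=v'(b)+v'(\omega(\theta_1,\dots,\theta_{n-1},D'_1))\geq A(v')-v'(\m).\qedhere
\]
\end{proof}

\section{Construction of the divisor}

We keep the assumption \eqref{star} and set $q=d^{1/n}$. Let $\Sigma_k$ be the set of maps $g\circ f^j$ with $g\in G$ and $0\leq j\leq k$. From now on we assume the following condition, which holds for singular $X$ by Proposition \ref{propbound}.
\begin{description}
\item[(H)] There is a constant $C$ such that, for every $k$, some $v\in\Val$ satisfies $A(v')\leq Cv'(\m)$ for all $F\in\Sigma_k$ and all $F$-preimages $v'$ of $v$.
\end{description}
The valuations in (H) need not be invariant. We shall obtain an invariant one as the unique minimizer of the volume under suitable constraints.

Call a subset $\cK\subset\Val$ \emph{admissible} if it is defined by the inequality $A(v)\leq1$ together with a family of inequalities
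\[
A(v)\leq a\,v(h)+b\qquad(h\in R,\ a>0,\ b\geq0).
\]
We recall two results on graded sequences of $\m$-primary ideals. By Xu \cite[Thm 1.1]{Xu}, a finite log canonical threshold of such a sequence is computed by an element of $\Val$. So for a multiplicative filtration $\fb_\bullet$ with finite threshold there is $\nu\in\Val$ with
\begin{equation}\label{xu}
A(\nu)=\lct(\fb_\bullet)\quad\text{and}\quad\fb_t\subset\fa_t(\nu)\text{ for all }t;\qquad\text{in particular }\vol(\nu)\leq\vol(\fb_\bullet).
\end{equation}
By Xu--Zhuang \cite[Thm 3.11]{XZ21}, the sequence $\sum_i\fa_i\cap\fa'_{m-i}$ has threshold at most $\lct(\fa_\bullet)+\lct(\fa'_\bullet)$.

The key lemma is a quantitative form of the convexity of the volume along geodesics, which is due to Xu--Zhuang \cite{XZ21} and Blum--Liu--Qi \cite{BLQ}.

\begin{lm}\label{keylm}
For every $\delta>0$ there is $\eta>0$ with the following property. Let $u_0,u_1$ lie in an admissible set $\cK$, and assume that $u_1(h)\geq(1+\delta)u_0(h)$ for some $0\neq h\in\m$. Then some $\nu\in\cK$ satisfies
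\[
\vol(\nu)\leq\tfrac12\big(\vol(u_0)+\vol(u_1)\big)-\eta.
\]
\end{lm}

\begin{proof}
Put $\fb_t=\sum_{\alpha+\beta\geq2t}\fa_\alpha(u_0)\cap\fa_\beta(u_1)$ and take $\nu$ as in \eqref{xu}. Then $A(\nu)\leq\frac12(A(u_0)+A(u_1))$, and $\nu\geq\frac12(u_0+u_1)$ on $R$. Hence $\nu\in\cK$, and it remains to bound $\vol(\fb_\bullet)$.

Let $N(\alpha,\beta)$ be the dimension of $\gr^\alpha_{u_0}\gr^\beta_{u_1}R$. Two filtrations of a finite-dimensional space have a common adapted basis. So the colengths of $\fa_t(u_0)$, $\fa_t(u_1)$ and $\fb_t$ are the sums of $N(\alpha,\beta)$ over $\alpha<t$, over $\beta<t$ and over $\alpha+\beta<2t$ respectively. Taking Laplace transforms, we find
\begin{equation}\label{laplace}
\vol(u_0)+\vol(u_1)-2\vol(\fb_\bullet)=\lim_{t\to\infty}t^{-n}\sum_{\alpha,\beta}N(\alpha,\beta)\big(e^{-\alpha/2t}-e^{-\beta/2t}\big)^2.
\end{equation}
Take $t=p\,u_0(h)$ with $p$ a large integer. Put $j=\lceil\delta t/2C_0\rceil$, and let $W$ be a vector space complement of $\m^j$ in $R$. By \eqref{izumi}, every non-zero element of $h^pW$ satisfies $u_0\leq(1+\delta/2)t$ and $u_1\geq(1+\delta)t$. So the sum of the $N(\alpha,\beta)$ over $\alpha\leq(1+\delta/2)t$ and $\beta\geq(1+\delta)t$ is at least $\dim W\geq j^n/n!$. The limit in \eqref{laplace} is therefore at least
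\[
2\eta:=\frac{(\delta/2C_0)^n}{n!}\big(e^{-(1+\delta/2)/2}-e^{-(1+\delta)/2}\big)^2.\qedhere
\]
\end{proof}

\begin{prop}\label{propmin}
Let $\cK_1\supset\cK_2\supset\cdots$ be non-empty admissible sets such that the numbers $V_k=\inf_{\cK_k}\vol$ are bounded. Then $\cK=\bigcap\cK_k$ is non-empty, and the volume has a unique minimizer on $\cK$.
\end{prop}

\begin{proof}
The sequence $V_k$ increases to a limit $V$. Choose $u_k\in\cK_k$ with $\vol(u_k)\to V$. Apply Lemma \ref{keylm} in $\cK_k$ to $u_k$ and $u_l$, for $l\geq k$, in both orders. It shows that $u_l/u_k\to1$ uniformly on $\m\setminus\{0\}$ as $k\to\infty$. So $u_k$ converges to a valuation $u_\infty$ with
\[
\vol(u_\infty)=V,\qquad\lct(\fa_\bullet(u_\infty))\leq\liminf A(u_k).
\]
The valuation $\nu$ given by \eqref{xu} for $\fa_\bullet(u_\infty)$ satisfies $\nu\geq u_\infty$ and $A(\nu)\leq\liminf A(u_k)$. Thus $\nu\in\cK$ and $\vol(\nu)\leq V$, so $\nu$ is a minimizer. Uniqueness follows from Lemma \ref{keylm}.
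\end{proof}

\begin{prop}\label{propeigen}
There is a $G$-invariant $u\in\Val$ whose only $f$-preimage is $u/q$.
\end{prop}

\begin{proof}
Let $\cK_k$ be the set of $v\in\Val$ such that $A(v')\leq q^{-j}$ for all $F=g\circ f^j\in\Sigma_k$ and all $F$-preimages $v'$ of $v$. By \eqref{ram} and by \eqref{newton} applied to $J_F$, this set is admissible.

We check the hypotheses of Proposition \ref{propmin}. Take $v$ as in (H), normalized by $A(v)=1$. Then $v(\m)\geq1/C$, so $\vol(v)\leq C^ne(\m)$. Fix $F=g\circ f^j\in\Sigma_k$, and let $v''$ be an $F$-preimage for which $t=v''(\m)$ is minimal. We have $t\leq v(\m)\leq C_0$.

Put $p=\lceil C_0/t\rceil$. An element of $\m^p$ has value at least $C_0$ at every preimage. By \eqref{newton} and \eqref{izumi}, the $i$-th coefficient of its characteristic polynomial lies in $F^*(\m^i)$. So $\m^p$ is integral over $F^*(\m)R$. Comparing multiplicities gives $d^je(\m)\leq p^ne(\m)$, whence $t\leq2C_0q^{-j}$.

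Let $v'$ be any $F$-preimage and let $0\neq h\in\m$. By \eqref{izumi} and (H),
\[
v'(\m)\ord_\m(F^*h)\leq v(h)=v''(F^*h)\leq C_0Ct\,\ord_\m(F^*h).
\]
Hence $A(v')\leq Cv'(\m)\leq2C_0^2C^2q^{-j}$. So $v/C_2\in\cK_k$ for a constant $C_2$ independent of $k$, and the $V_k$ are bounded.

Let $u$ be the minimizer of the volume on $\cK=\bigcap\cK_k$. The set $\cK$ and the volume are $G$-invariant, so $u$ is $G$-invariant. Let $u'$ be an $f$-preimage of $u$. Since $f\circ G\subset G\circ f$, we have $qu'\in\cK$. By \eqref{volineq} we have $\vol(qu')\leq\vol(u)$. So $qu'=u$ by uniqueness.
\end{proof}

We now replace $f$ by $f^n$. Then $q$ is an integer, equal to the original degree, and $\deg f=q^n$. Call $u\in\Val$ \emph{invariant} if it is $G$-invariant and its only $f$-preimage is $u/q$.

\begin{lm}\label{lmpert}
Let $u$ be invariant. Write $u=u_\alpha$ as a monomial valuation at the generic point $\xi$ of a stratum of a smooth model, with equations $y_1,\dots,y_\rho$ and $\Q$-linearly independent weights $\alpha$. Then $u_\beta$ is invariant for all $\beta$ close to $\alpha$.
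\end{lm}

\begin{proof}
Choose an affine chart containing $\xi$, and finitely many generators of its ring which include the $y_i$. The initial forms of their pull-backs by $f$, taken for $u_\alpha$, are monomials in $\kappa(\xi)[y^{\pm1}]$. For $\beta$ close to $\alpha$, the initial forms for $u_\beta$ are the same monomials. Therefore $u_\beta\circ f^*$ is centred at $\xi$ and induces the same endomorphism of $\kappa(\xi)$ as $u_\alpha\circ f^*$.

By the independence of the weights, the initial form of $f^*y_i$ is $c_iy_i^q$ with $c_i\in\kappa(\xi)^*$. Hence $u_\beta\circ f^*=qu_\beta$, and the induced endomorphism of $\kappa(\xi)[y^{\pm1}]$ does not depend on $\beta$. It has degree $\deg f$ for $\beta=\alpha$, hence for all $\beta$. So there is no other preimage. The same argument with $q=1$ applies to the elements of $G$.
\end{proof}

Taking $\beta$ rational, we obtain an invariant divisorial valuation.

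\section{The cone structure}\label{seccone}

We first replace this divisor by one whose associated graded ring has good singularities. We then show that the degeneration of $X$ to this graded ring is trivial.

\begin{prop}\label{propkollar}
There is an invariant divisorial valuation $u$ such that $S=\gr_uR$ is finitely generated and $\Spec S$ is of klt type.
\end{prop}

\begin{proof}
Let $v=\ord_E$ be invariant, and put $c=A(v)$ and $\fa_\bullet=\fa_\bullet(v)$. For $\nu\in\Val$ we set
\[
\nu(\fa_\bullet)=\inf_{0\neq h\in\m}\nu(h)/v(h),\qquad a(\nu)=A(\nu)-c\,\nu(\fa_\bullet).
\]
Let $\nu'$ be an $f$-preimage of $\nu$. The inclusion $f^*\fa_t\subset\fa_{qt}$ gives $\nu(\fa_\bullet)\geq q\nu'(\fa_\bullet)$, and \eqref{newton}, applied to $v$ and to $\nu$, gives the opposite inequality. By \eqref{ram} we have $v(J_f)=(q-1)c$, so $\nu'(J_f)\geq(q-1)c\,\nu'(\fa_\bullet)$. Using \eqref{ram} again we obtain
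\[
a(\nu)\geq a(\nu').
\]
Iterating, $a(\nu)\geq-cq^{-k}\nu(\fa_\bullet)$ for all $k$. So $a\geq0$, that is $\lct(\fa_\bullet)=c$. Let $\cW=\{a=0\}$; it is $G$-invariant and contains $v$. If $\nu\in\cW$, then $\nu'\in\cW$ and $A(\nu')=A(\nu)/q$.

The set $\cW\cap\{A\leq1\}$ is admissible. Let $u$ be the minimizer of the volume on it. Then $u$ minimizes $A^n\vol$ on $\cW$, and it is invariant by the last paragraph of the proof of Proposition \ref{propeigen}.

We claim that $u$ minimizes the normalized volume of a klt pair. For small $\epsilon>0$ and large $m$, the pair $(X,\fa_m^{(c-\epsilon)/m})$ is klt and $E$ has log discrepancy at most $\epsilon$. So $\bigoplus\fa_m$ is finitely generated, by \cite[Cor.~1.4.3]{BCHM} (see \cite{Blu}). Take $m$ sufficiently divisible, and let $\Gamma$ be $c/m$ times the average of many general divisors defined by elements of $\fa_m$. Then $(X,\Gamma)$ is log canonical, and its log canonical places in $\Val$ are the elements of $\cW$.

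Let $P\subset Y\to X$ be a Koll\'ar component of the klt pair $(X,(1-\epsilon)\Gamma)$ at $x$, and let $\Gamma_Y$ be the strict transform of $\Gamma$. The pair $(Y,P+(1-\epsilon)\Gamma_Y)$ is plt. By the ACC for log canonical thresholds \cite{HMX}, the pair $(Y,P+\Gamma_Y)$ is log canonical as soon as $\epsilon$ is smaller than a constant independent of $P$. Fix such an $\epsilon$. The log discrepancy of $v$ for $(Y,P+\Gamma_Y)$ is $-A_{X,\Gamma}(P)\,v(P)$, and $v(P)>0$. Hence $\ord_P\in\cW$.

On $\cW$, the normalized volume of $(X,(1-\epsilon)\Gamma)$ equals $\epsilon^nA^n\vol$. Its infimum over all valuations centred at $x$ is the infimum over Koll\'ar components \cite[Thm 2.5]{LX}. This proves the claim.

By the stable degeneration theorem \cite[Thm 1.2]{XZ25}, $\gr_uR$ is finitely generated and its spectrum underlies a klt pair. A small rational perturbation of the weights does not change this ring \cite[Lemma 2.10]{LX}, and it preserves invariance by Lemma \ref{lmpert}.
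\end{proof}

We normalize $u$ to have value group $\mathbb Z$, and we put $X_0=\Spec S$. The map $f^*$ induces an injective endomorphism $\varphi$ of $S$ which multiplies degrees by $q$. Since $u$ has a single preimage, \eqref{newton} shows that $S$ is integral over $\varphi(S)$. So $\varphi$ is finite, of degree $q^n$.

Let $y$ be a logarithmic basis of $u$ and put $\omega_0=\overline{(\omega/\dlog y)}\cdot\dlog\bar y$. This form does not depend on $y$, and it generates the canonical sheaf of $X_0$. Indeed, $X_0$ is the normal Cartier divisor $\{s=0\}$ in $\Spec\bigoplus_{j\in\mathbb Z}\fa_j(u)s^{-j}$. On this variety the form $s^{-A(u)}\omega\wedge\dlog s$ has divisor $-X_0$ and residue $\pm\omega_0$. In particular $X_0$ is klt.

Write $J_k=J_{f^k}$. Computing $\omega_0$ in the bases $y$ and $f^{k*}y$ gives $\varphi^{k*}\omega_0=\bar J_k\,\omega_0$. The trace of top-degree forms thus gives maps
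\[
T_k:S\to S,\qquad T_k(h)=\Tr_{\varphi^k}(h/\bar J_k),
\]
with $T_k=T_1^k$ and $T_k(\varphi^k(b)h)=b\,T_k(h)$. The next lemma is an analogue of strong $F$-regularity, and its proof imitates the theory of test ideals.

\begin{lm}\label{lmsplit}
For every homogeneous $0\neq c\in S$, there are $k$ and a homogeneous $h\in S$ with $T_k(ch)=1$.
\end{lm}

\begin{proof}
The homogeneous ideal $\tau=\sum_{k\geq0}T_k(cS)$ is non-zero and satisfies $T_1(\tau)\subset\tau$. It suffices to show that its zero set $V$ is empty.

We also write $\varphi$ for the induced map of $X_0$. Let $z\notin V$. Then $\tau$ contains an element which, on the scheme-theoretic fibre over $\varphi(z)$, equals $\bar J_1$ at $z$ and $0$ at the other points. Its image under $T_1$ takes at $\varphi(z)$ the value $\deg_z\varphi\neq0$. So $\varphi^{-1}(V)\subset V$. Since $\varphi$ is finite and surjective, equality holds and $\varphi$ permutes the components of $V$.

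Suppose that $V$ has a component $Z$, with ideal $\fp$. Choose $k$ with $\varphi^{-k}(Z)=Z$. As $Z$ is a cone, $\varphi^k|_Z$ has degree $q^{k\dim Z}$. So the local degree of $\varphi^{kl}$ at a general point of $Z$ is $q^{kl(n-\dim Z)}$, which tends to infinity with $l$. If $\bar J_k\notin\fp$, these maps are \'etale in codimension one near such a point. This is impossible, because the local fundamental group of the smooth locus of $X_0$ at a general point of $Z$ is a fixed finite group \cite{Bra}.

Hence $\bar J_k\in\fp$, and $\bar J_{kl}\in\fp^l$. For large $l$ there is thus $b\notin\fp$ with $b\bar J_{kl}\in\tau$. Let $b'$ be the norm of $b$ for $\varphi^{kl}$. Then $b$ divides $\varphi^{kl}(b')$, and $b'\notin\fp$ because $\fp$ is the only prime above $\fp$. We get
\[
q^{kln}\,b'=T_{kl}\big(\varphi^{kl}(b')\bar J_{kl}\big)\in\tau\subset\fp,
\]
a contradiction.
\end{proof}

\begin{prop}\label{propgraded}
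There is a $G$-equivariant isomorphism $R\simeq\prod_jS_j$ under which $u$ is the order function of the grading.
\end{prop}

\begin{proof}
Call a derivation $\theta$ of $K$ \emph{radial} if $u(\theta a-u(a)a)>u(a)$ for all $0\neq a\in R$. By Lemma \ref{lmlog}, the derivation $\theta_0=\sum u(y_j)D_j$ is radial. It may have poles, which we remove by taking a trace. Choose $0\neq c\in R$ with $c\theta_0\in\Der R$. By Lemma \ref{lmsplit} there are $k$ and $h\in R$ with $T_k(\bar c\bar h)=1$. Put $b=ch/J_k$ and
\[
\theta(a)=q^{-k}\Tr_{f^k}\big(b\cdot\theta_0(f^{k*}a)\big).
\]
This is a derivation. It preserves $R$, because $\Tr_{f^k}(J_k^{-1}R)\subset R$.

Since $u$ has a single preimage and there is no defect, we have $u(\Tr_{f^k}b')\geq q^{-k}u(b')$ for all $b'\in K$, and the trace is compatible with initial forms. Now $u(b)=0$ and the initial form of $\Tr_{f^k}b$ is $1$. Moreover $\theta_0(f^{k*}a)$ equals $q^ku(a)f^{k*}a$ up to terms of higher value. So $\theta$ is radial. After averaging we may assume that it commutes with $G$.

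The derivation $\theta$ preserves the ideals $\fa_j(u)$ and acts on $\gr^j_uR$ by the scalar $j$. So it is diagonalizable on each $R/\fa_j(u)$. As $R$ is complete, it is the product of the eigenspaces $R_j=\ker(\theta-j)$. These satisfy $R_iR_j\subset R_{i+j}$, and $R_j\to S_j$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Let $\widetilde X\to X$ be the local universal cover, with group $G$, and let $\tilde f$ be a lift of $f$. They satisfy \eqref{star}. If $X$ is not a quotient singularity, then $\widetilde X$ is singular, and (H) holds by Proposition \ref{propbound}. If $f$ has a totally invariant divisor, let $v$ be an extension to $\widetilde X$ of its valuation. All preimages of $v$ under the maps $g\circ\tilde f^j$ are then multiples of $G$-translates of $v$, so (H) holds again.

Let $u$ be the valuation of Proposition \ref{propkollar}. It is $G$-invariant and its only $\tilde f^n$-preimage is $u/d$. So its restriction to $X$ is totally invariant for $f^n$, which proves Theorem \ref{thmA}. Taking $G$-invariants in Proposition \ref{propgraded} gives $\widehat\cO_{X,x}\simeq\prod S_j^G$. The leading part of $(f^n)^*$ is the restriction of $\varphi$ to $S^G$, which is finite. This proves Theorem \ref{thmB}.
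\end{proof}

\section{Conclusion}

We end with some consequences of the two theorems. Recall that two germs with isomorphic completed local rings are analytically isomorphic \cite{Art}.

\begin{proof}[Proof of Corollary \ref{cormain}]
If $X$ is not a quotient singularity, apply Theorem \ref{thmB}. If $X=\C^n/G$, choose $G$-invariant forms $h_1,\dots,h_n$ of the same degree at least two, with no common zero outside the origin. The composite $\C^n/G\xrightarrow{h}\C^n\to\C^n/G$ is a non-invertible homogeneous finite endomorphism. The converse is clear. The last assertion follows from \cite[Thm B]{BdFF}.
\end{proof}

On a smooth germ, the degree of a map and its rate of attraction can vary independently. On a singularity which is not a quotient they determine each other.

\begin{cor}
In the situation of Theorem \ref{thmA}, let $c_k$ be the largest integer with $f^{k*}\m\subset\m^{c_k}$. Then $\lim c_k^{1/k}=d^{1/n}$. In particular $f$ is superattracting.
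\end{cor}

\begin{proof}
The sequence $c_k$ is supermultiplicative, so the limit exists. The valuation $u$ satisfies $u(f^{nk*}\m)=d^ku(\m)$, and it is comparable to $\ord_\m$ by \eqref{izumi}.
\end{proof}

Once the endomorphism is homogeneous, projective arguments apply. The next statement is a local counterpart of Beauville's theorem on smooth hypersurfaces \cite{Bea}. Its proof uses the trace of differential forms, as in Kawakami--Totaro \cite{KT}.

\begin{cor}
A singular isolated complete intersection of dimension $n\geq3$ has a non-invertible finite endomorphism if and only if it is the threefold node $z_1z_2=z_3z_4$.
\end{cor}

\begin{proof}
The node has the endomorphism $z_i\mapsto z_i^2$. Conversely, the link of $X$ is simply connected, so a non-invertible endomorphism ramifies in codimension one. By Corollary \ref{cormain} we may assume that $X=\Spec S$ is graded and that the endomorphism $\varphi$ multiplies degrees by $q\geq2$. Embed $X$ minimally in $\C^{n+c}$, with weights $w_i$ and $c$ homogeneous equations.

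As $n\geq3$, the finite-dimensional module $T^1=\operatorname{Ext}^1(\Omega_X,\cO_X)$ equals $H^1(X^\circ,T_X)$ \cite{Sch}. Contraction with $\omega$ identifies it with $H^1(X^\circ,\Omega^{n-1})$. On this space $\varphi^*$ is injective, thanks to the trace, and it multiplies degrees by $q$. So the space is concentrated in degree $0$. Hence $T^1$ is concentrated in degree $-\deg\omega$, and $\m T^1=0$.

Now $T^1$ is the quotient of $S^c$ by the $n+c$ columns of the Jacobian matrix. These columns must therefore generate $\m S^c$, which needs $c(n+c)$ generators. So $c=1$, and the equation has non-degenerate Hessian. If $\delta$ is its degree, the Hessian gives $\sum w_i=(n+1)\delta/2$. Moreover $T^1$ lies in degree $-\delta$, so $\delta=\deg\omega=\sum w_i-\delta$. Thus $n=3$.
\end{proof}

For cones, the local problem and the global problem now coincide whenever the grading is unique.

\begin{cor}
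Let $V$ be a Fano manifold with no non-trivial $\C^*$-action, and let $\mathcal M$ be an ample line bundle proportional to $-K_V$. The vertex of $\Spec\bigoplus_mH^0(V,\mathcal M^m)$ has a non-invertible finite endomorphism only if $V$ has a polarized endomorphism of degree at least two.
\end{cor}

\begin{proof}
The vertex is an isolated klt singularity. A torus of automorphisms containing the standard $\C^*$ acts on $V$, so it equals this $\C^*$. Maximal tori of automorphisms of the singularity are conjugate \cite{HM}. Hence the grading given by Corollary \ref{cormain} is the standard one, up to an automorphism and a rescaling. The homogeneous endomorphism then descends to $V$.
\end{proof}

For example, a del Pezzo surface of degree at most five has a finite automorphism group and no non-invertible endomorphism \cite{Nak}. So every finite endomorphism of the vertex of its anticanonical cone is an automorphism.

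\begin{thebibliography}{BCHM}
\small
\bibitem[Art]{Art} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).
\bibitem[Bea]{Bea} A. Beauville, \emph{Endomorphisms of hypersurfaces and other manifolds}, Int. Math. Res. Not. (2001).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Blu]{Blu} H. Blum, \emph{On divisors computing MLD's and LCT's}, Bull. Korean Math. Soc. 58 (2021).
\bibitem[BLQ]{BLQ} H. Blum, Y. Liu, L. Qi, \emph{Convexity of multiplicities of filtrations on local rings}, arXiv:2208.04902.
\bibitem[BdFF]{BdFF} S. Boucksom, T. de Fernex, C. Favre, \emph{The volume of an isolated singularity}, Duke Math. J. 161 (2012).
\bibitem[Bra]{Bra} L. Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. 226 (2021).
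\bibitem[BH14]{BH14} A. Broustet, A. H\"oring, \emph{Singularities of varieties admitting an endomorphism}, Math. Ann. 360 (2014).
\bibitem[BH26]{BH26} A. Broustet, A. H\"oring, \emph{Singularities of totally invariant hypersurfaces of endomorphisms}, arXiv:2609.08633.
\bibitem[Cut]{Cut} S. D. Cutkosky, \emph{Multiplicities associated to graded families of ideals}, Algebra Number Theory 7 (2013).
\bibitem[DB]{DB} \emph{Endomorphisms and higher Du Bois singularities}, preprint, arXiv:2612.29848.
\bibitem[ELS]{ELS} L. Ein, R. Lazarsfeld, K. Smith, \emph{Uniform approximation of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math. 125 (2003).
\bibitem[Fav]{Fav} C. Favre, \emph{Holomorphic self-maps of singular rational surfaces}, Publ. Mat. 54 (2010).
\bibitem[FR]{FR} C. Favre, M. Ruggiero, \emph{Normal surface singularities admitting contracting automorphisms}, arXiv:1302.6319.
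\bibitem[FL]{FL} B. Fu, J. Liu, \emph{The affine closure of cotangent bundles of horospherical spaces}, arXiv:2502.06383.
\bibitem[GR]{GR} W. Gignac, M. Ruggiero, \emph{Local dynamics of non-invertible maps near normal surface singularities}, arXiv:1704.04726.
\bibitem[GKKP]{GKKP} D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).
\bibitem[HMX]{HMX} C. Hacon, J. McKernan, C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).
\bibitem[HM]{HM} H. Hauser, G. M\"uller, \emph{Algebraic singularities have maximal reductive automorphism groups}, Nagoya Math. J. 113 (1989).
\bibitem[H\"or]{Hor} A. H\"oring, \emph{Totally invariant divisors of endomorphisms of projective spaces}, arXiv:1601.06427.
\bibitem[Kal]{Kal} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
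\bibitem[KT]{KT} T. Kawakami, B. Totaro, \emph{Endomorphisms of varieties and Bott vanishing}, J. Algebraic Geom. 34 (2025).
\bibitem[Keb]{Keb} S. Kebekus, \emph{Pull-back morphisms for reflexive differential forms}, Adv. Math. 245 (2013).
\bibitem[Kon]{Kon} N. Kononenko, \emph{Affinizations of cotangent bundles of reductive group compactifications}, arXiv:2612.34489.
\bibitem[Li]{Li} C. Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).
\bibitem[LX]{LX} C. Li, C. Xu, \emph{Stability of valuations: higher rational rank}, arXiv:1707.05561.
\bibitem[LM]{LM} Y. Luo, S. Meng, \emph{Totally invariant subvarieties of $\mathbf P^n$}, arXiv:2610.10103.
\bibitem[Mab]{Mab} Y. Mabed, \emph{Totally invariant divisors of non trivial endomorphisms of the projective space}, arXiv:2111.14410.
\bibitem[MY]{MY} Y. Matsuzawa, S. Yoshikawa, \emph{Totally invariant subsets of endomorphisms of projective space}, arXiv:2611.36041.
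\bibitem[MYY]{MYY} J. Moraga, J. I. Y\'a\~nez, W. Yeong, \emph{Polarized endomorphisms of log Calabi--Yau pairs}, preprint (2024).
\bibitem[Mor]{Mor} K. Morvan, \emph{Singularities admitting contracting automorphisms}, arXiv:2412.11583.
\bibitem[Nak]{Nak} N. Nakayama, \emph{Ruled surfaces with non-trivial surjective endomorphisms}, Kyushu J. Math. 56 (2002).
\bibitem[Sch]{Sch} M. Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. 14 (1971).
\bibitem[Wah]{Wah} J. Wahl, \emph{A characteristic number for links of surface singularities}, J. Amer. Math. Soc. 3 (1990).
\bibitem[Xu]{Xu} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).
\bibitem[XZ21]{XZ21} C. Xu, Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, arXiv:2005.08303.
\bibitem[XZ25]{XZ25} C. Xu, Z. Zhuang, \emph{Stable degenerations of singularities}, arXiv:2205.10915.
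\bibitem[Yos]{Yos} S. Yoshikawa, \emph{Singularities of non-$\Q$-Gorenstein varieties admitting a polarized endomorphism}, Int. Math. Res. Not. (2022).
\bibitem[Zha]{Zha} Y. Zhang, \emph{On isolated singularities with noninvertible finite endomorphism}, arXiv:1510.02731.
\end{thebibliography}

\end{document}
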